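\documentclass[10pt,twoside,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Removable sets under lower Ricci bounds]{Removable sets for Lipschitz harmonic functions in spaces with lower Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

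\begin{document}

\begin{abstract}
We solve the Painlev\'e problem for Lipschitz harmonic functions on non-collapsed $\RCD(K,n)$ spaces without boundary, which include all non-collapsed Ricci limits, and on all Alexandrov spaces of dimension $n\ge2$. A compact set is non-removable if and only if it contains a bi-Lipschitz copy of a non-removable subset of $\R^n$. Thus removability depends only on the set as a metric space and is characterized by a Jones--Wolff potential. A set of finite $\cH^{n-1}$ measure is removable exactly when it is purely unrectifiable. A version of the theorem holds in the regular part of any $\RCD(K,N)$ space. The same method shows that absolutely continuous harmonic measure is rectifiable.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Which compact sets can be singular sets of harmonic functions of a given regularity? For H\"older functions the answer depends only on the size of the set. For Lipschitz functions it depends on its geometry. In this paper we answer the Lipschitz question in non-smooth spaces with Ricci curvature bounded from below.

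We first recall the Euclidean theory. Carleson \cite{Car} characterized removability for H\"older harmonic functions by a Hausdorff measure, and Harvey and Polking \cite{HP} treated general linear equations. The Lipschitz endpoint is the real variable form of Painlev\'e's problem on bounded analytic functions, and it took several more decades. David and Mattila \cite{DM} in the plane, and Nazarov, Tolsa and Volberg \cite{NTV} in all dimensions, proved the analogue of Vitushkin's conjecture: {\it a compact subset of $\R^n$ of finite $\cH^{n-1}$ measure is removable for Lipschitz harmonic functions if and only if it is purely unrectifiable.} Arbitrary compact sets were characterized by Tolsa \cite{To1} in the plane. In higher dimensions this was done by D\k{a}browski and Tolsa \cite{DT}, building on Volberg's work \cite{Vo}. Parts of the theory extend to elliptic operators on $\R^n$ with H\"older or Dini type coefficients \cite{PPT,MMPT}. See \cite{To4} for a survey.

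Chousionis and Tyson \cite{CT} carried the Harvey--Polking theory to Carnot groups. They set the Lipschitz endpoint aside, and closed by asking about removability in metric measure spaces. In doubling spaces with a Poincar\'e inequality, the bounded and H\"older classes were studied by A.~Bj\"orn \cite{Bj} and M\"ak\"al\"ainen \cite{Ma}. The Lipschitz class has been studied in Carnot groups \cite{CM,CMT}, where the fundamental solution is a convolution kernel. We know of no earlier geometric criterion for it in a general class of non-smooth spaces.

We work in $\RCD(K,N)$ spaces. Harmonic functions are locally Lipschitz there, so the problem is meaningful. They need not be any smoother: the length of the gradient vanishes at sharp singular points \cite{DN}, and such points may be dense. The gradient of the Green function is therefore not a Calder\'on--Zygmund kernel. Bi-Lipschitz coordinates, recently announced near regular points \cite{OA}, do not resolve this, because they lead to operators with merely bounded coefficients.

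Our main result is Theorem \ref{thm:main}: {\it in a non-collapsed $\RCD(K,n)$ space without boundary, a compact set is non-removable if and only if it contains a bi-Lipschitz copy of a non-removable subset of $\R^n$.} No assumption is made on the Hausdorff measure or the density of the set. It follows that removability depends only on $n$ and on the metric of the set itself (Corollary \ref{cor:invariance}), and that Vitushkin's conjecture holds in these spaces (Theorem \ref{thm:vitushkin}). Corollary \ref{cor:alex} covers Alexandrov spaces with or without boundary. Theorem \ref{thm:general} allows collapsed and weighted spaces, provided the set is essentially contained in the regular part. Theorem \ref{thm:hm} extends the rectifiability theorem for harmonic measure of \cite{AHM}. We use the Euclidean theorems and do not reprove them.

The proof rests on a gap between two codimensions. Hessians of harmonic functions are square integrable, which is a condition of codimension two, while removability is decided in codimension one. As a result, at almost every point of a measure with codimension one growth, the metric tensor of a harmonic chart converges at the rate $r^{1/2}$. On a set of positive measure the limiting tensor can then be made Euclidean by a $C^{1,1/4}$ change of variables. In such a chart, solutions can be transferred in both directions with summable errors. Finally, a linear algebra argument removes the dependence on the chart, by extending the bi-Lipschitz invariance theorem of \cite{To2,DT} to maps defined only on the set.

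Several ingredients come from elsewhere. The use of the obstacle problem is due to Kilpel\"ainen and Zhong \cite{KZ}; see also \cite{Ma,GM}. The covering argument for harmonic charts follows Cheeger and Colding \cite{CC} and, in codimension one, Bru\`e, Pasqualetto and Semola \cite{BPS1}. The change of variables is a variant of the Lusin type theorems of Alberti \cite{Al} and Balogh \cite{Ba}. Freezing the coefficients in a layer potential is as in \cite{PPT,MMPT}.

Section \ref{sec:background} collects the background. Section \ref{sec:charts} constructs the charts and proves the Euclidean invariance result. Section \ref{sec:main} contains the removability theorems. Section \ref{sec:finite} treats sets of finite measure and harmonic measure, and ends with the cases that remain open.

\section{Definitions and notation}\label{sec:background}

\subsection{$\RCD$ spaces}

Throughout, $(X,d,\m)$ is an $\RCD(K,N)$ space with $N<\infty$ and $\supp\m=X$, and $n$ is an integer with $2\le n\le N$. We refer to \cite{Gi} for the calculus on such spaces. We write $V(x,r)=\m(B(x,r))$. The space is proper and geodesic. For $0<r\le R\le10$ we have the doubling and Poincar\'e inequalities \cite{Ra}
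$$
V(x,R)\le C\Big(\frac Rr\Big)^NV(x,r),\qquad
\fint_{B(x,r)}|f-f_{B(x,r)}|\,d\m\le Cr\Big(\fint_{B(x,r)}|\nabla f|^2d\m\Big)^{1/2}.
$$
The {\it codimension one Hausdorff measure} is
$$
\cH^h(A)=\lim_{\delta\to0}\ \inf\Big\{\sum_i\frac{V(x_i,r_i)}{r_i}:A\subset\bigcup_iB(x_i,r_i),\ r_i\le\delta\Big\}.
$$
We denote by $\cR_n$ the Borel set of points whose only measured tangent is $\R^n$ with normalized Lebesgue measure.

The space is {\it non-collapsed} if $N=n$ and $\m=\cH^n$. In that case $V(x,r)\asymp r^n$ for $r\le1$ and $x$ in a bounded set, so $\cH^h$ and $\cH^{n-1}$ have the same null sets. A non-collapsed space is {\it without boundary} if no tangent is a half-space. Then $\dim_{\cH}(X\setminus\cR_n)\le n-2$ \cite{DG}. Non-collapsed Ricci limits have no boundary \cite{CC}.

A set is {\it purely unrectifiable} if it meets every Lipschitz image of a subset of $\R^{n-1}$ in an $\cH^{n-1}$-null set.

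\subsection{Harmonic functions}

For $u\in W^{1,2}_\loc(\Omega)$, the Laplacian $\Delta u$ is the functional $\varphi\mapsto-\int\langle\nabla u,\nabla\varphi\rangle\,d\m$ on compactly supported Lipschitz functions. We call $u$ harmonic, subharmonic or superharmonic if $\Delta u=0$, $\Delta u\ge0$ or $\Delta u\le0$, respectively. In the last two cases $\Delta u$ is a Radon measure.

\begin{definition}
A compact set $E\subset X$ is {\it removable} if, for every open $\Omega\subset X$, every locally Lipschitz function on $\Omega$ which is harmonic in $\Omega\setminus E$ is harmonic in $\Omega$.
\end{definition}

In $\R^n$ this agrees with the usual definition; see Remark \ref{rem:euclid}.

The {\it Gram matrix} of a Lipschitz harmonic map $\Phi$ into $\R^n$ is the bounded matrix function $g=(\langle\nabla\Phi^i,\nabla\Phi^j\rangle)$. Let $\Delta_0$ be the Euclidean Laplacian. The chain rule gives, for $h\in C^2(\R^n)$,
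\begin{equation}\label{chain}
\Delta(h\circ\Phi)=(\Delta_0h)\circ\Phi+\tr\big[(g-I)\,(D^2h)\circ\Phi\big].
\end{equation}
We also use the following facts, for small radii $r$.

\begin{itemize}
\item[(H1)] \cite[Chapter 8]{BB} Continuous superharmonic functions satisfy the strong minimum principle. There are $q>0$ and $\Lambda\ge2$ such that, for continuous $w\ge0$ on $B(x,\Lambda r)$ and any $p>0$,
\begin{align*}
\Big(\fint_{B(x,2r)}w^q\,d\m\Big)^{1/q}&\le C\inf_{B(x,2r)}w&&\text{if $w$ is superharmonic,}\\
\sup_{B(x,r)}w&\le C_p\Big(\fint_{B(x,2r)}w^p\,d\m\Big)^{1/p}&&\text{if $w$ is subharmonic.}
\end{align*}
\item[(H2)] \cite{Ji} If $\Delta u=f\in L^\infty$ in $B(x,2r)$, then $u$ is Lipschitz in $B(x,r)$, and there
$$|\nabla u|\le Cr^{-1}\Big(\fint_{B(x,2r)}u^2\,d\m\Big)^{1/2}+Cr\|f\|_\infty .$$
\item[(H3)] \cite{JLZ} The kernel of the heat semigroup $P_t$ satisfies, for $0<t\le1$,
$$p_t(y,z)+\sqrt t\,|\nabla_yp_t(y,z)|\le C\,V(y,\sqrt t)^{-1}e^{-d(y,z)^2/5t}.$$
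\item[(H4)] \cite[\S1.3]{BPS2} Let $x\in\cR_n$ and $\delta>0$. For all sufficiently small $r$ there is a Lipschitz harmonic map $\Phi:B(x,5r)\to\R^n$ with $g\in W^{1,2}_\loc$ and
$$\fint_{B(x,5r)}\big(|g-I|+r^2|\nabla g|^2\big)\,d\m\le\delta .$$
This is a splitting map, for which $|\nabla g|\le C_N|\operatorname{Hess}\Phi|$ by \cite{Gi}.
\item[(H5)] \cite{AH} Along a pointed measured Gromov--Hausdorff convergent sequence of $\RCD(K,N)$ spaces, a locally uniform limit of equi-Lipschitz harmonic maps is harmonic, and the integrals of the Gram matrices over interior balls converge.
\end{itemize}

\subsection{The Euclidean theory}

Let $\sigma$ be a compactly supported Radon measure on $\R^n$. Put
$$
\theta_\sigma(z,r)=\frac{\sigma(B(z,r))}{r^{n-1}},\qquad
\beta_\sigma(z,r)^2=\inf_P\frac1{r^{n+1}}\int_{B(z,r)}\dist(w,P)^2\,d\sigma(w),
$$
where $P$ ranges over affine hyperplanes. The {\it Jones--Wolff potential} and {\it energy} of $\sigma$ are
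\begin{gather*}
W_\sigma(z)=\sup_{r>0}\theta_\sigma(z,r)+\Big(\int_0^\infty\beta_\sigma(z,r)^2\theta_\sigma(z,r)\frac{dr}r\Big)^{1/2},\\
J(\sigma)=\int\!\!\int_0^\infty\beta_\sigma(z,r)^2\theta_\sigma(z,r)\frac{dr}r\,d\sigma(z).
\end{gather*}
We say that $\sigma$ has {\it growth} if $\theta_\sigma$ is bounded. We call $\sigma$ {\it admissible} if it is nonzero, has no atoms, and the truncated Riesz transforms
$$
R_\eps(f\sigma)(z)=\int_{|z-w|>\eps}\frac{z-w}{|z-w|^n}f(w)\,d\sigma(w)
$$
are uniformly bounded on $L^2(\sigma)$. The restriction of an admissible measure to a set of positive measure is admissible. Let $\Gamma$ be the fundamental solution of $-\Delta_0$.

\begin{theorem}\label{thm:euclid}
Let $S\subset\R^n$ be compact.
\begin{enumerate}
\item {\rm(\cite{To1,Vo}, \cite[Corollaries 1.5 and 1.6]{DT})} $S$ is non-removable if and only if it carries a nonzero measure $\sigma$ with one of the following properties: $\sigma$ is admissible; $\sigma$ has growth and $J(\sigma)<\infty$; $W_\sigma\le1$ on $S$; $\nabla\Gamma*\sigma\in L^\infty(\R^n)$. Each of these four properties gives a characterization by itself.
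\item {\rm(\cite[Theorem 1.2 and Corollary 1.3]{DT})} An admissible measure has growth and finite energy. Its image under a bi-Lipschitz map of $\R^n$ onto itself is admissible.
\item {\rm(Nazarov, Treil and Volberg; see \cite[Theorem 8.13]{To3} and \cite{AHM})} Suppose that $\sigma(S)>0$, and that $\sup_r\theta_\sigma(z,r)$ and $\sup_\eps|R_\eps\sigma(z)|$ are finite for each $z\in S$. Then the restriction of $\sigma$ to some Borel subset of $S$ is admissible.
\item {\rm(\cite{DM,NTV})} If $\cH^{n-1}(S)<\infty$, then $S$ is removable if and only if it is purely unrectifiable.
\end{enumerate}
\end{theorem}

Fix a smooth radial function $\phi\ge0$ of integral one, supported in the unit ball and positive for $|z|\le\frac12$. Set $\phi_\eps=\eps^{-n}\phi(\cdot/\eps)$, $\Gamma_\eps=\Gamma*\phi_\eps$ and $k_\eps=\nabla\Gamma_\eps$. Then $\Delta_0\Gamma_\eps=-\phi_\eps$, the function $k_\eps(z)$ is a fixed multiple of $z/|z|^n$ for $|z|\ge\eps$, and
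\begin{equation}\label{kernel}
|D^jk_\eps(z)|\le C(|z|+\eps)^{1-n-j},\qquad j=0,1,2.
\end{equation}

\section{Flat charts and bi-Lipschitz maps}\label{sec:charts}

\subsection{Harmonic charts in codimension one}

\begin{definition}\label{def:flat}
A {\it flat chart} consists of
\begin{itemize}
\item a ball $U=B(x_0,3\rho)$ with $\rho\le\frac14$ and $\m(X\setminus U)>0$,
\item a compact set $F\subset B(x_0,\rho)$,
\item a Lipschitz harmonic map $\Phi:U\to\R^n$,
\item a bi-Lipschitz homeomorphism $\Psi$ of $\R^n$ with $\frac14$-H\"older differential,
\end{itemize}
subject to the following conditions. For $x\in F$ put $L_x=D\Psi(\Phi(x))$ and $\Theta_x=L_x(\Phi-\Phi(x))$, and let $g_x$ be the Gram matrix of $\Theta_x$. Then, with $C$ independent of $x\in F$,
\begin{enumerate}
\item[(a)] $C^{-1}d(x,y)\le|\Phi(y)-\Phi(x)|\le Cd(x,y)$ for all $y\in U$;
\item[(b)] $C^{-1}r^n\le V(x,r)\le Cr^n$ for $0<r\le4\rho$;
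\item[(c)] $\int_{B(x,r)\cap U}|g_x-I|\,d\m\le Cr^{n+1/2}$ for all $r>0$.
\end{enumerate}
We write $T=\Psi\circ\Phi$. This map is bi-Lipschitz on $F$.
\end{definition}

We record two consequences. First, let $e_x=\mathbf 1_U\,|g_x-I|\,d(x,\cdot)^{-n}$. Summing (c) over dyadic annuli gives
\begin{equation}\label{ex}
\int_{B(x,r)}e_x\,d\m\le Cr^{1/2},\qquad x\in F,\ r>0 .
\end{equation}
Second, for $x\in F$, $z\in\R^n$ and $\eps>0$,
\begin{equation}\label{compare}
\big|k_\eps\big(\Psi(z)-T(x)\big)-k_\eps\big(L_x(z-\Phi(x))\big)\big|\le C|z-\Phi(x)|^{5/4-n}.
\end{equation}
Indeed, both arguments have length comparable to $|z-\Phi(x)|$, and they differ by $O(|z-\Phi(x)|^{5/4})$. So \eqref{compare} follows from \eqref{kernel}, with $j=1$ when $|z-\Phi(x)|$ is small and with $j=0$ otherwise.

\begin{proposition}[Existence of flat charts]\label{prop:flat}
Let $\mu$ be a nonzero finite Borel measure which vanishes on $\cH^h$-null sets and is concentrated on a Borel set $E\subset\cR_n$. Let $\Omega\supset E$ be open. Then there is a flat chart with $\overline U\subset\Omega$, $F\subset E$ and $\mu(F)>0$.
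\end{proposition}

The proof needs three lemmas.

\begin{lemma}\label{lem:rate}
There are countably many Lipschitz harmonic maps $\Phi_i:B_i\to\R^n$, Borel sets $G_i\subset B_i$ and constants $r_i,C_i>0$ with the following properties. We have $\cH^h(\cR_n\setminus\bigcup_iG_i)=0$. For each $x\in G_i$ we have $B(x,r_i)\subset B_i$, and there is a symmetric matrix $A(x)$, with $\frac12I\le A(x)\le2I$, such that the Gram matrix $g$ of $\Phi_i$ satisfies
\begin{equation}\label{rate}
\fint_{B(x,s)}|g-A(x)|\,d\m\le C_is^{1/2},\qquad0<s\le r_i .
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta>0$ be small in terms of $K$ and $N$. Let $Z_j$ be the set of $x\in\cR_n$ at which (H4) holds for all $r\le1/j$. Since $\cR_n=\bigcup_jZ_j$ and $X$ is separable, it suffices to treat $Z_j\cap B(x,r)$, where $x\in Z_j$ and $r\le1/j$.

Take $\Phi$ on $B(x,5r)$ from (H4). Let $G$ be the Borel set of $y\in B(x,r)$ such that
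$$
\fint_{B(y,s)}|\nabla g|^2\,d\m\le\frac{\sqrt\delta}{rs}\qquad\text{for all }0<s\le r .
$$
For $y\in G$, the Poincar\'e inequality bounds the mean oscillation of $g$ on $B(y,s)$ by $C\delta^{1/4}(s/r)^{1/2}$. Summing over dyadic scales, we see that the averages of $g$ converge to a matrix $A(y)$, and that
$$
\fint_{B(y,s)}|g-A(y)|\,d\m\le C\delta^{1/4}(s/r)^{1/2}.
$$
Taking $s=r$ and using (H4) gives $|A(y)-I|\le C\delta^{1/4}$. So $G$ has the properties required of the sets $G_i$.

Each $y\in Z_j\cap B(x,r)\setminus G$ has a radius $s_y\le r$ with
$$
\frac{V(y,s_y)}{s_y}<\frac r{\sqrt\delta}\int_{B(y,s_y)}|\nabla g|^2\,d\m .
$$
By the $5r$-covering theorem and (H4), these points are covered by balls $B(y_k,5s_k)$ with $y_k\in Z_j$ and
$$
\sum_k\frac{V(y_k,5s_k)}{5s_k}\le C\sqrt\delta\,\frac{V(x,r)}r\le\frac12\,\frac{V(x,r)}r .
$$
By doubling, the first inequality also gives $(s_k/r)^{N-1}\le C\sqrt\delta$. Hence $5s_k\le r/2$.

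Repeat the construction in each ball $B(y_k,5s_k)$, and continue. After $m$ steps, the points that remain are covered by balls of radius at most $2^{-m}r$, and the corresponding sum is at most $2^{-m}V(x,r)/r$. So the points that always remain form an $\cH^h$-null set.
\end{proof}

\begin{lemma}\label{lem:volume}
Let $x\in G_i\cap\cR_n$ and $\Theta=A(x)^{-1/2}(\Phi_i-\Phi_i(x))$. Then $|\Theta(y)|/d(x,y)\to1$ as $y\to x$, and $V(x,r)\asymp r^n$ as $r\to0$.
\end{lemma}

\begin{proof}
Let $\tilde g$ be the Gram matrix of $\Theta$. By \eqref{rate}, $\fint_{B(x,r)}|\tilde g-I|\,d\m\le Cr^{1/2}$. Given $y_k\to x$, put $t_k=d(x,y_k)$ and rescale the metric by $1/t_k$. The rescaled spaces converge to $\R^n$. By (H5), a subsequence of $\Theta/t_k$ converges locally uniformly to a Lipschitz harmonic map of $\R^n$ which vanishes at $0$. Such a map is linear, and its Gram matrix is $I$. Hence $|\Theta(y_k)|/t_k\to1$ along the subsequence. This proves the first claim.

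Now work in a ball about $x$ on which $\frac12d(x,\cdot)\le|\Theta|\le2d(x,\cdot)$. Let $u\in W^{1,2}_\loc$ be continuous, with $\Delta u$ a measure. For small $r$ set
$$
m_u(r)=r^{-n}\int\phi(\Theta/r)\,u\,d\m .
$$
Let $\chi\in C_c^\infty(\R^n)$ be the radial function with $\nabla\chi(z)=z\phi(z)$. Since $\Delta_0\chi=n\phi+z\cdot\nabla\phi$, we have $rm_u'(r)=-r^{-n}\int(\Delta_0\chi)(\Theta/r)\,u\,d\m$. Testing $\Delta u$ with $\chi(\Theta/r)$ and using \eqref{chain}, we obtain
\begin{equation}\label{mean}
rm_u'(r)=-r^{2-n}\int\chi(\Theta/r)\,d(\Delta u)+r^{-n}\int u\,\tr\big[(\tilde g-I)(D^2\chi)(\Theta/r)\big]\,d\m .
\end{equation}
Take $u=1$. By doubling, $m_1(r)\asymp V(x,r)/r^n$, and \eqref{mean} gives $|rm_1'(r)|\le Cr^{1/2}m_1(r)$. So $\log m_1(r)$ has a finite limit as $r\to0$.
\end{proof}

\begin{lemma}[Flattening]\label{lem:lusin}
Let $\sigma$ be a nonzero finite measure on a compact set $S\subset\R^n$, and let $L:S\to GL(n,\R)$ be $\frac12$-H\"older. Then there are a compact set $S'\subset S$ with $\sigma(S')>0$ and a bi-Lipschitz homeomorphism $\Psi$ of $\R^n$, with $\frac14$-H\"older differential, such that $D\Psi=L$ on $S'$.
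\end{lemma}

\begin{proof}
Given a translate of the dyadic grid, let $N_k$ be the open $k^{-2}2^{-k}$-neighborhood of the faces of the cubes of side $2^{-k}$. The average of $\sigma(N_k)$ over translations by $[0,1]^n$ is at most $2nk^{-2}\sigma(S)$. So we may fix a grid with $\sum_k\sigma(N_k)<\infty$. For every large $k_0$ there is then a cube $Q_0$ of side $2^{-k_0}$ for which the compact set
$$
S'=S\cap\overline{Q_0}\setminus\bigcup_{k\ge k_0}N_k
$$
has positive measure.

For each dyadic cube $Q\subset Q_0$ of side $2^{-k}$ which meets $S'$, choose $z_Q\in S'\cap Q$. Choose also a smooth function $\eta_Q$, supported in the interior of $Q$ and equal to $1$ near $S'\cap Q$, with $|D^j\eta_Q|\le C(k^22^k)^j$ for $j\le2$. Let $\hat Q$ denote the parent of $Q$. For $k>k_0$, sum over such cubes of side $2^{-k}$ to define
$$
\psi_k(z)=\sum_Q\eta_Q(z)\big(L(z_Q)-L(z_{\hat Q})\big)(z-z_Q),\qquad
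\Psi(z)=L(z_{Q_0})z+\sum_{k>k_0}\psi_k(z).
$$
The terms of $\psi_k$ have disjoint supports, and $|L(z_Q)-L(z_{\hat Q})|\le C2^{-k/2}$. Hence
$$
|\psi_k|\le C2^{-3k/2},\qquad|D\psi_k|\le Ck^22^{-k/2},\qquad|D^2\psi_k|\le Ck^42^{k/2}.
$$
By interpolation, the $\frac14$-H\"older seminorm of $D\psi_k$ is at most $Ck^42^{-k/4}$, which is summable. Moreover, $\sup|D\Psi-L(z_{Q_0})|\to0$ as $k_0\to\infty$, while $L^{-1}$ is bounded on $S$. So $\Psi$ is a bi-Lipschitz homeomorphism when $k_0$ is large. At $z\in S'$ the series for $D\Psi(z)$ telescopes to $L(z)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
By Lemma \ref{lem:rate}, $\mu(E\cap G_i)>0$ for some $i$. Put $\Phi=\Phi_i$. By Lemma \ref{lem:volume}, each $x\in E\cap G_i$ satisfies the inequalities in (a) and (b), with some constant $C$, in some ball about $x$. A countable decomposition gives a compact subset of positive measure on which the constant and the radius are uniform. Intersect this subset with a sufficiently small closed ball, keeping positive measure. We obtain $U$ and a compact set $F_1\subset B(x_0,\rho)$ for which (a) and (b) hold, $\overline U\subset\Omega$, and $4\rho\le r_i$.

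For $x,x'\in F_1$ and $s=d(x,x')$, apply \eqref{rate} on the balls $B(x,s)\subset B(x',2s)$. This gives $|A(x)-A(x')|\le Cs^{1/2}$. So $\Phi(x)\mapsto A(x)^{-1/2}$ is $\frac12$-H\"older on $\Phi(F_1)$. Apply Lemma \ref{lem:lusin} to this function and the measure $\Phi_\#(\mu|_{F_1})$, and set $F=F_1\cap\Phi^{-1}(S')$. For $x\in F$ we have $L_x=A(x)^{-1/2}$, and so $g_x-I=L_x(g-A(x))L_x$. Now (c) follows from \eqref{rate} and (b).
\end{proof}

\subsection{Bi-Lipschitz maps defined on a subset}

Theorem \ref{thm:euclid}(2) concerns maps of the whole space. Transition maps between our charts are bi-Lipschitz only on compact subsets, and in general such maps have no bi-Lipschitz extension.

\begin{proposition}\label{prop:subset}
Let $\sigma$ be an admissible measure carried by a compact set $S\subset\R^n$, and let $f:S\to\R^n$ be bi-Lipschitz. Then $f(S)$ is non-removable.
\end{proposition}

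\begin{proof}
Extend $f$ to a Lipschitz map of $\R^n$. Let $\mathcal M$ be the finite set of $n\times n$ matrices with entries in $\{0,1\}$. Fix $t>0$ so small that each map
$$
\varphi_M(z)=z+tMf(z),\qquad M\in\mathcal M,
$$
is a $2$-bi-Lipschitz homeomorphism of $\R^n$. By Theorem \ref{thm:euclid}(2), the measures $\tau_M=(\varphi_M)_\#\sigma$ have finite energy. The measure $\tau=f_\#\sigma$ has growth, so it is enough to show that $J(\tau)<\infty$.

For a ball $B$ and a map $\varphi$ into $\R^n$, put
$$
D_\varphi(B)=\inf_{|a|=1,\ c\in\R}\int_B(a\cdot\varphi-c)^2\,d\sigma .
$$
We claim that
\begin{equation}\label{minmax}
t^2D_f(B)\le C(n)\max_{M\in\mathcal M}D_{\varphi_M}(B).
\end{equation}
Consider the nonnegative quadratic form
$$
q(a,b)=\inf_{c\in\R}\int_B\big(a\cdot z+t\,b\cdot f(z)-c\big)^2\,d\sigma(z)
$$
on $\R^n\times\R^n$, with eigenvalues $\lambda_1\le\dots\le\lambda_{2n}$. The subspace $\{0\}\times\R^n$ meets the span of the first $n+1$ eigenvectors nontrivially. Hence $t^2D_f(B)\le\lambda_{n+1}$.

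Let $(P_1\ P_2)$ be the $n\times2n$ matrix whose rows are orthonormal eigenvectors for $\lambda_{n+1},\dots,\lambda_{2n}$. Then
$$
D_{\varphi_M}(B)=\min_{|a|=1}q(a,M^Ta)\ge\lambda_{n+1}\min_{|a|=1}\big|(P_1+P_2M^T)a\big|^2 .
$$
Consider the polynomial $M\mapsto\det(P_1+P_2M^T)$ on the space of all $n\times n$ matrices. It is not identically zero, because graphs are dense among the $n$-dimensional subspaces of $\R^{2n}$, so some graph is transversal to the kernel of $(P_1\ P_2)$. It is affine in each entry of $M$, because each entry occurs in only one column. Hence it does not vanish on all of $\mathcal M$. The matrices with orthonormal rows form a compact set, so the maximum over $\mathcal M$ of the least singular value of $P_1+P_2M^T$ is at least some $c(n)>0$. This proves \eqref{minmax}.

Let $\ell$ be the bi-Lipschitz constant of $f$ on $S$, and let $z\in S$. Then
$$
S\cap f^{-1}\big(B(f(z),r)\big)\subset B(z,\ell r),\qquad
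\varphi_M\big(B(z,\ell r)\big)\subset B(\varphi_M(z),2\ell r).
$$
Together with \eqref{minmax}, these inclusions give
$$
(\beta_\tau^2\theta_\tau)(f(z),r)\le C\sum_{M\in\mathcal M}(\beta_{\tau_M}^2\theta_{\tau_M})(\varphi_M(z),2\ell r).
$$
Integrating against $\frac{dr}r\,d\sigma(z)$, we obtain $J(\tau)\le C\sum_MJ(\tau_M)<\infty$.
\end{proof}

\section{Removable sets for Lipschitz harmonic functions}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $X$ be a non-collapsed $\RCD(K,n)$ space without boundary, $n\ge2$. For a compact set $E\subset X$ the following are equivalent:
\begin{enumerate}
\item $E$ is not removable for Lipschitz harmonic functions;
\item some compact subset of $E$ is bi-Lipschitz equivalent to a non-removable subset of $\R^n$;
\item there are a compact set $F\subset E$, a bi-Lipschitz map $f:F\to\R^n$ and a nonzero measure $\sigma$ on $f(F)$ with $W_\sigma\le1$ on $f(F)$.
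\end{enumerate}
\end{theorem}

Condition (2) refers only to the metric space $(E,d)$. This gives the following.

\begin{corollary}\label{cor:invariance}
Let $E\subset X$ and $E'\subset X'$ be bi-Lipschitz equivalent compact subsets of two such spaces of the same dimension. Then $E$ is removable if and only if $E'$ is.
\end{corollary}

In a collapsed space the reference measure also plays a role.

\begin{theorem}\label{thm:general}
Let $X$ be an $\RCD(K,N)$ space, let $n\ge2$, and let $E\subset X$ be compact with $\cH^h(E\setminus\cR_n)=0$. Then $E$ is non-removable if and only if it contains a compact set $F$ which is bi-Lipschitz equivalent to a non-removable subset of $\R^n$ and satisfies
\begin{equation}\label{density}
\inf\big\{r^{-n}V(x,r):x\in F,\ 0<r\le1\big\}>0 .
\end{equation}
\end{theorem}

In a non-collapsed space without boundary, both $\cH^h(E\setminus\cR_n)=0$ and \eqref{density} hold automatically. So Theorem \ref{thm:main} follows from Theorem \ref{thm:general} and Theorem \ref{thm:euclid}(1).

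The first step in the proof of Theorem \ref{thm:general} replaces an arbitrary solution by a superharmonic one. The argument is that of \cite{KZ}, with H\"older exponent one.

\begin{lemma}\label{lem:positive}
If $E$ is non-removable, then there are a ball $B$ and a locally Lipschitz function $v$ on $B$ such that $-\Delta v$ is a nonzero positive measure concentrated on $E$.
\end{lemma}

\begin{proof}
Harmonicity is a local property. So there are a small ball $B$ and a $1$-Lipschitz function $u$ on a neighborhood of $\overline B$ which is harmonic in $B\setminus E$ but not in $B$. Let $v_\pm$ minimize $\int_B|\nabla v|^2\,d\m$ subject to $v\ge\pm u$ and $v\mp u\in W^{1,2}_0(B)$. By \cite[Chapters 7 and 8]{BB}, $v_\pm$ is continuous and superharmonic in $B$, and harmonic where $v_\pm>\pm u$.

If both $v_+$ and $v_-$ were harmonic, uniqueness for the Dirichlet problem would give $u\le v_+=-v_-\le u$, and $u$ would be harmonic. After changing the sign of $u$ if necessary, we may therefore assume that $v=v_+$ is not harmonic.

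In each component of $B\setminus E$, the function $v-u\ge0$ is superharmonic. So it is either identically zero or strictly positive there. In both cases $v$ is harmonic in the component. Thus $-\Delta v$ is concentrated on $E$.

It remains to prove the Lipschitz bound. Suppose that $v(x)=u(x)$ and $B(x,\Lambda r)\subset B$. On this ball, $w=v-u(x)+\Lambda r$ is nonnegative and superharmonic, with $w(x)=\Lambda r$. Where $w>2\Lambda r$ we have $v>u$, so $(w-2\Lambda r)_+$ is subharmonic. The two inequalities in (H1) now give $\sup_{B(x,r)}w\le Cr$. In other words,
$$
\sup_{B(x,r)}|v-v(x)|\le Cr .
$$
Suppose next that $v(y)>u(y)$, and apply (H2) in a ball about $y$ of radius comparable to $\dist(y,\{v=u\})$. By the last estimate, $|\nabla v|$ is bounded on the part of $\{v>u\}$ that lies in any compact subset of $B$. On $\{v=u\}$ we have $|\nabla v|=|\nabla u|\le1$ almost everywhere. Hence $v$ is locally Lipschitz.
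\end{proof}

\begin{remark}\label{rem:euclid}
Let $X=\R^n$, $\mu=-\Delta v$ and $0\le\eta\in C_c^\infty(B)$. Then $\Gamma*(\eta\mu)$ differs from $\eta v$ by the potential of a bounded compactly supported function. So it is Lipschitz on $\R^n$, and it is harmonic off $E$. Our definition of removability therefore agrees with the usual one, in which $\Omega\supset E$.
\end{remark}

The next two propositions transfer solutions through a flat chart.

\begin{proposition}\label{prop:down}
Consider a flat chart. Let $v$ be continuous and in $W^{1,2}$ on a neighborhood of $\overline U$, with $\Delta v=\mu$ or $\Delta v=-\mu$, where $\mu\ge0$ and $\mu(F)>0$. Suppose that for each $x\in F$ there is $C_x$ with
$$
|v(y)-v(x)|\le C_x\,d(x,y),\qquad y\in U .
$$
Then $T(F)$ is non-removable in $\R^n$.
\end{proposition}

\begin{proof}
Let $\sigma=T_\#(\mu|_U)$, so that $\sigma(T(F))>0$. Fix $x\in F$; constants may depend on $x$. By (a), there is $r_0>0$ such that $h\circ\Theta_x$ is supported in $B(x,\rho)$ whenever $h\in C_c^\infty(B(0,r_0))$. For such $h$, test $\Delta(v-v(x))$ with $h\circ\Theta_x$ and use \eqref{chain}. This gives
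\begin{equation}\label{test}
\Big|\int_Uh\circ\Theta_x\,d\mu\Big|\le C\int_Ud(x,\cdot)\Big(|\Delta_0h|\circ\Theta_x+|g_x-I|\;|D^2h|\circ\Theta_x\Big)\,d\m .
\end{equation}

First take $h=\phi(\cdot/r)$ with $r$ small. By (a) and (b), and since $\mu(U)<\infty$, we get
\begin{equation}\label{growth}
\mu(B(x,r)\cap U)\le Cr^{n-1}\qquad\text{for all }r>0 .
\end{equation}
By (a) again, $\sup_r\theta_\sigma(T(x),r)<\infty$.

Next let $\zeta\in C_c^\infty(B(0,r_0))$ equal $1$ near $0$, and let $h$ be a component of $\zeta k_\eps$ with $\eps$ small. Then
$$
|\Delta_0h(z)|\le C\eps^{-1-n}\mathbf 1_{\{|z|\le\eps\}}+C,\qquad|D^2h(z)|\le C|z|^{-1-n}.
$$
By (a), (b) and \eqref{ex}, the right side of \eqref{test} is at most $C+C\int e_x\,d\m\le C$. Since $(1-\zeta)k_\eps$ is uniformly bounded, it follows that
$$
\Big|\int_Uk_\eps\circ\Theta_x\,d\mu\Big|\le C .
$$
By \eqref{growth}, $\int_Ud(x,\cdot)^{5/4-n}\,d\mu<\infty$. So \eqref{compare}, with $z=\Phi(y)$, gives
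$$
\Big|\int k_\eps\big(w-T(x)\big)\,d\sigma(w)\Big|\le C .
$$
This integral differs from a fixed multiple of $R_\eps\sigma(T(x))$ by $O(\theta_\sigma(T(x),2\eps))$. Hence $\sup_\eps|R_\eps\sigma(T(x))|<\infty$ for every $x\in F$. The conclusion follows from parts (3) and (1) of Theorem \ref{thm:euclid}.
\end{proof}

\begin{proposition}\label{prop:up}
Consider a flat chart for which $T(F)$ is non-removable in $\R^n$. Then $F$ is non-removable in $X$.
\end{proposition}

\begin{proof}
Choose a nonzero measure $\sigma$ on $T(F)$ with $\nabla\Gamma*\sigma\in L^\infty$. By the divergence theorem, $\sigma$ has growth. Let $\mu$ be the measure on $F$ with $T_\#\mu=\sigma$. Then $\mu(B(y,r))\le Cr^{n-1}$ for every ball, and $\Phi_\#\mu$ has growth. Below, constants are independent of $\eps$.

\smallskip
{\it Step 1: an approximate solution.} Define a smooth function on $\R^n$ by
$$
H_\eps(z)=\int\Gamma_\eps\big(L_x(z-\Phi(x))\big)\,d\mu(x).
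$$
Its gradient is $\int L_x^Tk_\eps(L_x(z-\Phi(x)))\,d\mu(x)$. We have $|L_x-D\Psi(z)|\le C|z-\Phi(x)|^{1/4}$. So \eqref{kernel} and \eqref{compare} give
$$
\big|\nabla H_\eps(z)-D\Psi(z)^T(k_\eps*\sigma)(\Psi(z))\big|\le C\int|z-\Phi(x)|^{5/4-n}\,d\mu(x)\le C .
$$
Also $k_\eps*\sigma=\phi_\eps*(\nabla\Gamma*\sigma)$ is uniformly bounded. Hence the functions
$$
w_\eps=H_\eps\circ\Phi=\int\Gamma_\eps\circ\Theta_x\,d\mu(x)
$$
are uniformly Lipschitz on $U$. By \eqref{chain}, $\Delta w_\eps=-a_\eps+f_\eps$ in $U$, where
$$
a_\eps=\int\phi_\eps\circ\Theta_x\,d\mu(x),\qquad
f_\eps=\int\tr\big[(g_x-I)(D^2\Gamma_\eps)\circ\Theta_x\big]\,d\mu(x).
$$
By (a) and (b), for small $\eps$ the function $a_\eps\ge0$ is supported within distance $C\eps$ of $F$, and $\int a_\eps\,d\m\asymp\mu(F)$. Extend $f_\eps$ by zero outside $U$. Each $f_\eps$ is bounded, and by \eqref{kernel} and (a),
$$
|f_\eps|\le Ce,\qquad\text{where }e=\int e_x\,d\mu(x).
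$$
By \eqref{ex}, $e\in L^1(\m)$.

\smallskip
{\it Step 2: a potential estimate for the error.} We claim that
\begin{equation}\label{potential}
\sup_{y\in U}\int_0^\rho\fint_{B(y,s)}e\,d\m\,ds<\infty .
\end{equation}
Fix $y\in U$ and $x\in F\setminus\{y\}$, and put $t=d(x,y)\le4\rho\le1$.

If $t/2\le s\le\rho$, then $B(y,s)\subset B(x,3s)$, and $V(y,s)\ge cs^n$ by doubling and (b). So \eqref{ex} gives $\fint_{B(y,s)}e_x\,d\m\le Cs^{1/2-n}$. Since $n\ge2$, these radii contribute at most $Ct^{3/2-n}$ to the integral in $s$.

If $s<t/2$, we have two bounds. Since $g_x$ is bounded, $\fint_{B(y,s)}e_x\,d\m\le Ct^{-n}$. Since $V(y,s)\ge c(s/t)^Nt^n$, \eqref{ex} gives $\fint_{B(y,s)}e_x\,d\m\le Ct^{1/2-n}(t/s)^N$. Their geometric mean with weights $1-\frac1{2N}$ and $\frac1{2N}$ is
$$
\fint_{B(y,s)}e_x\,d\m\le Ct^{-n+1/(4N)}(t/s)^{1/2}.
$$
Altogether,
$$
\int_0^\rho\fint_{B(y,s)}e_x\,d\m\,ds\le C\,d(x,y)^{1-n+1/(4N)}.
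$$
Integrating in $x$ and using the growth of $\mu$ proves \eqref{potential}.

\smallskip
{\it Step 3: correcting the error.} Put $q_\eps=\int_0^1P_tf_\eps\,dt$, so that $\Delta q_\eps=P_1f_\eps-f_\eps$. In (H3), write
$$
e^{-d(y,z)^2/5t}=\int_{d(y,z)}^\infty\frac{2s}{5t}e^{-s^2/5t}\,ds .
$$
This gives, for almost every $y\in U$,
$$
|\nabla q_\eps|(y)\le C\int_0^\infty\Big(\int_{B(y,s)}e\,d\m\Big)\int_0^1\frac{s\,e^{-s^2/5t}}{t^{3/2}V(y,\sqrt t)}\,dt\,ds .
$$
For $s\le\rho$, doubling bounds the inner integral by $C/V(y,s)$. The range $s\ge\rho$ contributes at most $C\|e\|_{L^1}$, because $V(y,\sqrt t)\ge ct^{N/2}$ on $U$. So $|\nabla q_\eps|\le C$ on $U$, by \eqref{potential}. By (H3) we also have $|P_1f_\eps|\le C\|e\|_{L^1}$ on $U$.

Let $b_\eps\in W^{1,2}_0(U)$ solve $\Delta b_\eps=P_1f_\eps$. Since $\m(X\setminus U)>0$, the energy estimate bounds $b_\eps$ uniformly in $L^2(U)$. By (H2), the functions $b_\eps$ are locally uniformly Lipschitz in $U$. Hence so are the functions
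$$
u_\eps=w_\eps+q_\eps-b_\eps,\qquad\text{which satisfy}\qquad\Delta u_\eps=-a_\eps .
$$
Subtract constants so that $u_\eps(x_0)=0$. Along a sequence $\eps\to0$, the functions $u_\eps$ converge locally uniformly, and weakly in $W^{1,2}_\loc(U)$, to a locally Lipschitz function $u$. Along a further subsequence, the measures $a_\eps\m$ converge weakly to a nonzero measure $\nu$ supported in $F$. Thus $\Delta u=-\nu$, and $F$ is non-removable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Suppose first that $E$ is non-removable. Take $v$ and $B$ from Lemma \ref{lem:positive}, and put $\mu=-\Delta v$. Testing with Lipschitz cutoffs shows that $\mu(B(x,r))\le CV(x,r)/r$ for small balls near any compact subset of $B$. So $\mu$ vanishes on $\cH^h$-null sets, and it is concentrated on $E\cap\cR_n$. Apply Proposition \ref{prop:flat} to the restriction of $\mu$ to a compact set of positive measure. We obtain a flat chart with $\overline U\subset B$, $F\subset E$ and $\mu(F)>0$. By Proposition \ref{prop:down}, $T(F)$ is non-removable. The map $T$ is bi-Lipschitz on $F$, and \eqref{density} follows from (b).

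Conversely, let $f$ be a bi-Lipschitz map from a non-removable compact set $S\subset\R^n$ onto a set $F_0\subset E$ which satisfies \eqref{density}. Choose an admissible measure $\sigma$ on $S$ and put $\mu=f_\#\sigma$. For $x\in F_0$ and $r\le1$,
$$
\mu(B(x,r))\le Cr^{n-1}\le C\,V(x,r)/r .
$$
By doubling, $\mu$ vanishes on $\cH^h$-null sets, so it is concentrated on $F_0\cap\cR_n$. Proposition \ref{prop:flat} gives a flat chart with $F\subset F_0$ and $\mu(F)>0$. The restriction of $\sigma$ to $f^{-1}(F)$ is admissible, and $T\circ f$ is bi-Lipschitz on this set. By Proposition \ref{prop:subset}, $T(F)$ is non-removable. By Proposition \ref{prop:up}, $F$ is non-removable, and hence so is $E$.
\end{proof}

On a space with boundary, our definition of harmonicity includes the Neumann condition. For Alexandrov spaces this case reduces to the previous one.

\begin{corollary}\label{cor:alex}
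Theorem \ref{thm:main} holds in every $n$-dimensional Alexandrov space $X$ with curvature bounded below, $n\ge2$, with or without boundary.
\end{corollary}

\begin{proof}
With the measure $\cH^n$, the space $X$ is a non-collapsed $\RCD$ space \cite{Pet,ZZ}. So we may assume that $\partial X\ne\emptyset$. By Perelman's theorem \cite{Per}, the double $\hat X=X\cup\iota(X)$ is an Alexandrov space without boundary; here $\iota$ is the reflection. A function is harmonic on an open subset of $X$ if and only if its even extension is harmonic.

If $E$ is non-removable in $X$, then $E\cup\iota(E)$ is non-removable in $\hat X$. So it contains a bi-Lipschitz copy of a compact set which carries an admissible measure. This measure charges the part corresponding to $E$ or the part corresponding to $\iota(E)$. In either case $E$ satisfies (2).

Conversely, if $E$ satisfies (2), then it is non-removable in $\hat X$. Take $v$ from Lemma \ref{lem:positive}. If $\supp\Delta v$ contains an interior point of $X$, then $v$ itself shows that $E$ is non-removable in $X$. Otherwise $\supp\Delta v\subset\partial X$, and we use the even function $v+v\circ\iota$ near a point of this support.
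\end{proof}

\section{Sets of finite measure and harmonic measure}\label{sec:finite}

\begin{theorem}\label{thm:vitushkin}
Let $X$ be as in Theorem \ref{thm:main} or Corollary \ref{cor:alex}. A compact set $E\subset X$ with $\cH^{n-1}(E)<\infty$ is removable for Lipschitz harmonic functions if and only if it is purely unrectifiable.
\end{theorem}

\begin{proof}
If $E$ is non-removable, it contains a bi-Lipschitz copy of a non-removable set $S\subset\R^n$, and $\cH^{n-1}(S)<\infty$. By Theorem \ref{thm:euclid}(4), $S$ is not purely unrectifiable, and so neither is $E$.

Conversely, suppose that $E$ is not purely unrectifiable. By Kirchheim's theorem \cite{Ki}, it contains a bi-Lipschitz copy of a compact subset of $\R^{n-1}$ of positive measure. That subset is non-removable in $\R^n$, by Theorem \ref{thm:euclid}(4). Hence $E$ is non-removable.
\end{proof}

Proposition \ref{prop:down} needs a Lipschitz bound only at the points of $F$. This gives a second application.

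\begin{theorem}\label{thm:hm}
Let $X$ be a non-collapsed $\RCD(K,n)$ space without boundary, $n\ge2$. Let $u\ge0$ be continuous and subharmonic in an open set $\Omega$, and put $\omega=\Delta u$. Suppose that $A\subset\{u=0\}$ is a Borel set with $\cH^{n-1}(A)<\infty$ and $\omega|_A\ll\cH^{n-1}$. Then $\omega|_A$ is concentrated on a countable union of Lipschitz images of subsets of $\R^{n-1}$.
\end{theorem}

For example, $u$ may be the Green function of a bounded Wiener regular domain, extended by zero and considered away from its pole. Then $\omega$ is harmonic measure. In $\R^n$ the result is due to Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg \cite{AHM}.

\begin{proof}[Proof of Theorem \ref{thm:hm}]
If the conclusion fails, there is a compact purely unrectifiable set $A'\subset A$ with $\omega(A')>0$. At $\cH^{n-1}$-almost every point $x$ we have $x\in\cR_n$ and $\limsup_{r\to0}r^{1-n}\omega(B(x,r))<\infty$. So we may assume that both hold at every point of $A'$. Proposition \ref{prop:flat} gives a flat chart with $\overline U\subset\Omega$, $F\subset A'$ and $\omega(F)>0$.

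Fix $x\in F$ and put $M(r)=\sup_{B(x,r)}u$. Define $m_u$ as in the proof of Lemma \ref{lem:volume}, with $\Theta=\Theta_x$. Since $u(x)=0$, we have $m_u(r)\to0$ as $r\to0$. By (H1), (a) and (b), $M(r)\le Cm_u(Cr)$ for small $r$. By \eqref{mean} and (c),
$$
|rm_u'(r)|\le Cr+Cr^{1/2}M(Cr).
$$
Since $M$ is bounded, integration gives $m_u(r)\le Cr^{1/2}$, and hence $M(r)\le Cr^{1/2}$. Integrating once more with this bound gives $M(r)\le Cr$.

So Proposition \ref{prop:down} applies, and $T(F)$ is non-removable. But $T(F)$ is purely unrectifiable and has finite $\cH^{n-1}$ measure. This contradicts Theorem \ref{thm:euclid}(4).
\end{proof}

We close with the limits of these results.

\begin{remark}
Doubling and a Poincar\'e inequality do not suffice for Theorem \ref{thm:hm}. David and Mayboroda \cite{DMay} found a weight on the plane, bounded above and below, for which harmonic measure on the four corner Cantor set is comparable to $\cH^1$.
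\end{remark}

\begin{remark}
Outside the Alexandrov case, we have not treated sets $E$ with $\cH^h(E\setminus\cR_n)>0$, such as subsets of positive measure of the boundary of an $\RCD$ space. We expect all such sets to be non-removable when $n$ is the essential dimension of $X$.
\end{remark}

\begin{remark}
Our arguments are qualitative, since the constants of a flat chart depend on the measure. It remains open whether Lipschitz harmonic capacity on a non-collapsed space is semiadditive, with a constant depending only on the curvature, dimension and volume bounds.
\end{remark}

\end{document}
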